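\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=31mm]{geometry}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black,urlcolor=blue]{hyperref}
\renewcommand{\baselinestretch}{1.1}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\tc}{\pi_{\textup{ch}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title{\bf Asymptotically Tight Bounds for Nonrepetitive Colouring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a \emph{nonrepetitive} colouring of a graph, the colours along a path never form a word of the form $ww$. Graphs of maximum degree $\Delta$ are known to have such colourings from arbitrary lists of size $\Delta^2+\Oh(\Delta^{5/3})$, and some of them are known to need $\Omega(\Delta^2/\log\Delta)$ colours. We improve both bounds. First we prove that lists of size $\Delta^2+\Oh(\Delta^{3/2}\log^2\Delta)$ suffice. Then we prove that $\Delta^2-\Oh(\Delta^{3/2}\log\Delta)$ colours can be necessary, even when all lists are equal and the girth is arbitrarily large. Hence the largest nonrepetitive chromatic number and the largest nonrepetitive choice number of a graph of maximum degree $\Delta$ are both $(1+o(1))\Delta^2$. This closes the logarithmic gap left by Alon, Grytczuk, Ha{\l}uszczak and Riordan in 2002.
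\end{abstract}

\section{Introduction}

Let $\phi$ be a colouring of the vertices of a graph\footnote{Graphs are finite and simple. A path is a sequence of distinct vertices in which consecutive vertices are adjacent. We write $N_G(v)$ for the set of neighbours of $v$ in $G$, and $[n]:=\{1,\dots,n\}$. Logarithms are natural unless a base is shown.} $G$. A path $(x_1,\dots,x_t,y_1,\dots,y_t)$ in $G$, where $t\geq1$, is \emph{repetitive} if $\phi(x_i)=\phi(y_i)$ for every $i\in[t]$. If there is no such path, then $\phi$ is \emph{nonrepetitive}. The least number of colours in a nonrepetitive colouring of $G$ is its \emph{nonrepetitive chromatic number} $\pi(G)$. The \emph{nonrepetitive choice number} $\tc(G)$ is the least $k$ such that, however each vertex is given a list of $k$ colours, a nonrepetitive colouring can be selected from the lists. Taking all lists equal shows that $\pi(G)\leq\tc(G)$.

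The subject goes back to Thue's theorem \cite{Thue} that $\pi(P)\leq 3$ for every path $P$. Rosenfeld \cite{Ros26} has recently extended this theorem to lists. Wood \cite{Wood} surveys the work on other graph classes.

This paper is about the largest values of $\pi$ and $\tc$ on graphs of given maximum degree. We prove a new upper bound, and a lower bound that matches it up to lower order terms.

\subsection{Upper Bounds}

Alon, Grytczuk, Ha{\l}uszczak and Riordan \cite{AGHR} showed that $\Oh(\Delta^2)$ colours suffice for graphs of maximum degree $\Delta$. After several reductions of the constant (see \cite{Gry,HJ}), Dujmovi\'c, Joret, Kozik and Wood \cite{DJKW} used entropy compression to bring it down to $1$. Their bound is
\begin{equation}\label{eq:old}
\tc(G)\leq\Delta^2+\Oh(\Delta^{5/3})\enspace.
\end{equation}
Gon\c{c}alves, Montassier and Pinlou \cite{GMP} lowered the coefficient of $\Delta^{5/3}$. Rosenfeld \cite{Ros20} then found a short counting proof of the slightly sharper bound
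$$\tc(G)\leq\Delta^2+3\cdot2^{-2/3}\Delta^{5/3}+2^{2/3}\Delta^{4/3}\enspace,$$
which Wanless and Wood \cite{WW} placed in a general framework. Harris and Srinivasan \cite{HS17} gave a polynomial-time algorithm for finding a colouring with $(1+o(1))\Delta^2$ colours.\footnote{The survey \cite{Wood} quotes the error term in \cite{HS17} as $\Oh(\Delta^{5/6})$. We take this to be a misprint for $\Oh(\Delta^{5/3})$; compare \cite[Theorem~5.7]{HS17}, where the relative error is $\Oh(\Delta^{-1/3})$.} Our first result reduces the exponent in \eqref{eq:old}.

\begin{theorem}\label{thm:upper}
Every graph $G$ with maximum degree $\Delta\geq2$ satisfies
$$\tc(G)\leq\Delta^2+\Oh(\Delta^{3/2}\log^2\Delta)\enspace.$$
\end{theorem}

Here is the idea, informally. With lists of size $(1+\eps)\Delta^2$, the counting proof of \eqref{eq:old} allows each vertex to lose about $\Delta/\eps^2$ colours to repetitive paths. This loss must be covered by the $\eps\Delta^2$ spare colours, which forces $\eps$ to have order at least $\Delta^{-1/3}$. However, the loss is this large only when nearly all of the graph has been coloured. We colour in $\Oh(\log\log\Delta)$ rounds, so that a large loss is charged only to the few vertices in the late rounds. The average loss is then about $\Delta/\eps$, up to logarithmic factors, and $\eps$ can be close to $\Delta^{-1/2}$. Most of the work goes into ensuring that the early rounds leave enough colours for \emph{every} later vertex.

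\subsection{Lower Bounds}

Using random graphs, Alon et al.\ \cite{AGHR} found graphs of maximum degree $\Delta$ with $\pi(G)=\Omega(\Delta^2/\log\Delta)$. To our knowledge this bound has not been improved since, and so even the order of magnitude of the extremal function was unknown; see \cite{Ros20,Wood}. We show that the logarithm can be removed, and that the constant $1$ of Dujmovi\'c et al.\ is optimal.

\begin{theorem}\label{thm:lower}
For every sufficiently large integer $\Delta$ and every integer $g\geq3$, there is a graph $G$ with maximum degree $\Delta$ and girth at least $g$ such that
$$\pi(G)\geq\Delta^2-40\,\Delta^{3/2}\log\Delta\enspace.$$
\end{theorem}

As in \cite{AGHR}, the proof takes a union bound over all colourings of a random graph. The new step is the estimate for a single colouring. We condition on the colouring having no repetitive path of a certain length, and show that many non-edges would then create such a path if they were added. It follows that the probability of having no such path falls very quickly as the density grows.

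Together, the two theorems determine both extremal functions asymptotically.

\begin{corollary}\label{cor:main}
The maximum of $\pi(G)$ and the maximum of $\tc(G)$, taken over all graphs $G$ with maximum degree $\Delta$, are both $\Delta^2\pm\Oh(\Delta^{3/2}\log^2\Delta)$.
\end{corollary}

\section{A Counting Framework}\label{sec:framework}

This section develops a tool for colouring in rounds. It makes no reference to graphs, and is needed only for Theorem~\ref{thm:upper}.

Fix an integer $k\geq2$, a finite set $V$, and a list $L(x)$ of $k$ colours for each $x\in V$. A \emph{partial colouring} is a function $\sigma$, defined on a set $\dom\sigma\subseteq V$, such that $\sigma(x)\in L(x)$ for each $x\in\dom\sigma$. We write $|\sigma|:=|\dom\sigma|$, and we write $\sigma\subseteq\phi$ if $\phi$ extends $\sigma$. A nonempty set $\HH$ of partial colourings is \emph{hereditary} if it is closed under restriction. For $\phi\in\HH$ and $u\notin\dom\phi$, a colour in $L(u)$ is \emph{available} at $u$ if giving it to $u$ extends $\phi$ to a member of $\HH$.

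A \emph{test} $\Psi$ is specified by a coefficient $\Psi[\sigma]\geq0$ for each partial colouring $\sigma$, including the empty one. Its value on a partial colouring $\phi$ is
$$\Psi(\phi):=\sum_{\sigma\subseteq\phi}\Psi[\sigma]\enspace,$$
and $\phi$ \emph{passes} $\Psi$ if $\Psi(\phi)<1$. Given a function $b:V\to[1,k]$, the \emph{weight} of $\sigma$ is
$$w_b(\sigma):=\prod_{x\in\dom\sigma}\frac1{b(x)}\enspace.$$
Let $(\Psi_i)_{i\in I}$ be a finite family of tests. The \emph{mass} of $\Psi_i$, and the \emph{load} of the family at $u\in V$, are respectively
$$\sum_{\sigma}\Psi_i[\sigma]\,w_b(\sigma)\qquad\text{and}\qquad
\sum_{i\in I}\;\sum_{\sigma:\,u\in\dom\sigma}\Psi_i[\sigma]\,w_b(\sigma)\enspace.$$
The family is \emph{$(b,\delta)$-light} if every mass and every load is at most $\delta$.

The first lemma handles one round. Its proof is a weighted form of Rosenfeld's counting argument \cite{Ros20,Ros26,WW}. Tests play a role similar to that of the fractional hitting sets of Harris and Srinivasan \cite{HS19}.

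\begin{lemma}\label{lem:one}
Let $\HH$ be hereditary, and let $(\Psi_i)_{i\in I}$ be $(b,\frac1{2k})$-light. Suppose that whenever $\phi\in\HH$ passes every $\Psi_i$ and $u\in V\setminus\dom\phi$, at least $b(u)+1$ colours are available at $u$. Then some $\phi\in\HH$ with domain $V$ passes every $\Psi_i$.
\end{lemma}

\begin{proof}
Define
$$p_i(\phi):=\max\{0,1-\Psi_i(\phi)\},\qquad P(\phi):=\prod_{h\in I}p_h(\phi),\qquad P_i(\phi):=\prod_{h\in I\setminus\{i\}}p_h(\phi)\enspace.$$
None of these quantities increases when $\phi$ is extended, and $P(\phi)>0$ exactly when $\phi$ passes every test. For $S\subseteq V$, let $\HH(S)$ be the set of members of $\HH$ with domain $S$, and let
$$Z(S):=\sum_{\phi\in\HH(S)}P(\phi)\qquad\text{and}\qquad Z_i(S):=\sum_{\phi\in\HH(S)}P_i(\phi)\enspace.$$
We prove the following two statements by induction on $|S|$:
\begin{itemize}
\item[(a)] $Z(S)\geq b(u)\,Z(S-u)$ for each $u\in S$;
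\item[(b)] $Z_i(S)\leq 2Z(S)$ for each $i\in I$.
\end{itemize}
Assume that both hold for all proper subsets of $S$. In the sums below, $\sigma$ ranges over partial colourings whose domain is contained in $S$.

For (a), let $\phi^-$ denote the restriction of $\phi\in\HH(S)$ to $S-u$. The assumption on available colours gives
\begin{equation}\label{eq:ext}
\sum_{\phi\in\HH(S)}P(\phi^-)\geq(b(u)+1)\,Z(S-u)\enspace.
\end{equation}
Changing one factor at a time, we have
$$P(\phi^-)-P(\phi)\leq\sum_i\big(p_i(\phi^-)-p_i(\phi)\big)P_i(\phi^-)
\leq\sum_i\;\sum_{\sigma\subseteq\phi:\,u\in\dom\sigma}\Psi_i[\sigma]\,P_i(\phi^-)\enspace.$$
Fix $i$, and fix $\sigma$ with $u\in\dom\sigma$. A member of $\HH(S)$ that extends $\sigma$ is determined by its restriction to $S\setminus\dom\sigma$, and this restriction belongs to $\HH$. By induction,
$$\sum_{\phi\in\HH(S):\,\sigma\subseteq\phi}P_i(\phi^-)\leq Z_i(S\setminus\dom\sigma)\leq2Z(S\setminus\dom\sigma)\leq2\,b(u)\,w_b(\sigma)\,Z(S-u)\enspace.$$
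The load at $u$ is at most $\frac1{2k}$ and $b(u)\leq k$. Hence the sum of $P(\phi^-)-P(\phi)$ over $\HH(S)$ is at most $Z(S-u)$. Subtracting this from \eqref{eq:ext} proves (a).

For (b), let $c:=\Psi_i[\varnothing]$, so that $c\leq\frac1{2k}$. Since $P_i(\phi)-P(\phi)\leq\Psi_i(\phi)P_i(\phi)$, the same restriction argument gives
$$Z_i(S)-Z(S)\leq\sum_\sigma\Psi_i[\sigma]\,Z_i(S\setminus\dom\sigma)
\leq c\,Z_i(S)+2Z(S)\sum_{\sigma\neq\varnothing}\Psi_i[\sigma]\,w_b(\sigma)\enspace.$$
Here we used (b) for proper subsets of $S$, and (a) for all subsets of $S$. The last sum is at most $\frac12-c$. Thus $(1-c)Z_i(S)\leq(2-2c)Z(S)$, which proves (b).

Finally, $Z(\varnothing)=\prod_i(1-\Psi_i[\varnothing])>0$. Hence $Z(V)>0$ by (a).
\end{proof}

In the next lemma, an element needs many available colours only until the end of its own round. In exchange, the tests must be much lighter. The proof tracks conditional weights, in the spirit of Erd\H{o}s and Selfridge \cite{ES}.

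\begin{lemma}\label{lem:rounds}
Let $V$ be the disjoint union of sets $V_1,\dots,V_J$, and let $b:V\to[1,k-J]$. Let $\HH$ be hereditary, and let $(\Psi_i)_{i\in I}$ be $(b,(2k^2)^{-J})$-light. Suppose that for all $j\in[J]$ and $u\in V_j$, and for every $\phi\in\HH$ that passes every $\Psi_i$ and satisfies $\dom\phi\subseteq(V_1\cup\dots\cup V_j)-u$, at least $b(u)+J$ colours are available at $u$. Then $\HH$ has a member with domain $V$.
\end{lemma}

\begin{proof}
We use induction on $J$. If $J=0$ then $V$ is empty and there is nothing to prove. Let $J\geq1$, and put $V':=V\setminus V_1$ and $\delta:=(2k^2)^{-J}$ and $\delta':=2k^2\delta\leq1$. Write $\sigma^1$ and $\sigma'$ for the restrictions of $\sigma$ to $V_1$ and $V'$. For $i\in I$ and $x\in V'$, define tests on $V_1$ by
$$M_i(\phi):=\sum_{\sigma:\,\sigma^1\subseteq\phi}\Psi_i[\sigma]\,w_{b+1}(\sigma')\qquad\text{and}\qquad
\Lambda_x(\phi):=\sum_{i\in I}\;\sum_{\substack{\sigma:\,\sigma^1\subseteq\phi\\x\in\dom\sigma}}\Psi_i[\sigma]\,w_{b+1}(\sigma')\enspace.$$
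Each of them has mass at most $\delta$ with respect to $b$. Moreover,
$$(1+|\sigma'|)\,w_{b+1}(\sigma')\leq\frac{1+|\sigma'|}{(1+1/k)^{|\sigma'|}}\,w_b(\sigma')\leq k\,w_b(\sigma')\enspace.$$
So the load of all these tests at $u\in V_1$ is
$$\sum_{i\in I}\;\sum_{\sigma:\,u\in\dom\sigma}\Psi_i[\sigma]\,w_b(\sigma^1)\,(1+|\sigma'|)\,w_{b+1}(\sigma')\leq k\delta\enspace.$$
Therefore the tests $M_i/\delta'$ and $\Lambda_x/\delta'$ form a $(b,\frac1{2k})$-light family on $V_1$. If $\dom\phi\subseteq V_1$ then $\Psi_i(\phi)\leq M_i(\phi)$, so passing $M_i/\delta'$ implies passing $\Psi_i$. Lemma~\ref{lem:one} thus applies on $V_1$. It gives $\phi_1\in\HH$ with domain $V_1$ such that $M_i(\phi_1)<\delta'$ and $\Lambda_x(\phi_1)<\delta'$ for all $i$ and $x$.

On $V'$, consider the hereditary set $\HH':=\{\psi:\phi_1\cup\psi\in\HH\}$ and the tests $\Psi_i'(\psi):=\Psi_i(\phi_1\cup\psi)$. With respect to $b+1$, the mass of $\Psi_i'$ is $M_i(\phi_1)$ and the load at $x$ is $\Lambda_x(\phi_1)$. So this family is $(b+1,(2k^2)^{-(J-1)})$-light. Since $b+J=(b+1)+(J-1)$, the induction hypothesis applies to $V_2,\dots,V_J$, and gives $\psi\in\HH'$ with domain $V'$. Then $\phi_1\cup\psi$ is as required.
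\end{proof}

\section{Upper Bound Proof}

From now on, $\HH$ is the set of nonrepetitive partial colourings of the graph under consideration; that is, those $\phi$ that are nonrepetitive on the subgraph induced by $\dom\phi$. This set is hereditary.

We first build light tests that limit the number of unavailable colours. The difficulty is that the paths excluding different colours may overlap. To deal with this we list the paths one at a time, and record each one only until it runs into those already listed. This device is modelled on the tree-graph inequalities of Aizenman and Newman \cite{AN}.

\begin{lemma}\label{lem:tests}
The following holds for every sufficiently large integer $k$, every integer $q$ with $1\leq q\leq\log k$, and every real $\eps$ with $k^{-1/4}\leq\eps\leq\frac12$. Let $H$ be a graph with lists of size $k$. Let $a:V(H)\to[1,2]$ satisfy
\begin{equation}\label{eq:degree}
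\sum_{y\in N_H(x)}a(y)\leq\sqrt{(1-\eps)k}\qquad\text{for all }x\in V(H)\enspace,
\end{equation}
and let $b(x):=k/a(x)$. Then there is a $(b,k^{2-q})$-light family $(\Psi_v)_{v\in V(H)}$ such that, if a nonrepetitive partial colouring leaves $v$ uncoloured and passes $\Psi_v$, then at most
$$300\,q^4(\log k)^3\,\sqrt k/\eps^2$$
colours in $L(v)$ are unavailable at $v$.
\end{lemma}

\begin{proof}
Let $\rho:=1-\eps$ and $D:=\sqrt{\rho k}$, and let
$$r:=\lceil q\log k\rceil,\qquad \ell:=\frac{2r}{\eps},\qquad \mu:=4qr,\qquad C:=\frac{4r\ell\mu\sqrt k}{\eps}=\frac{32qr^3\sqrt k}{\eps^2}\enspace.$$
Since $k$ is large, $\ell\leq k^{1/3}$ and $9C\leq300q^4(\log k)^3\sqrt k/\eps^2$.

We use two kinds of \emph{pieces}.
\begin{itemize}
\item A \emph{threat at $v$} is a path $(x_1,\dots,x_t,y_1,\dots,y_t)$ in $H$ together with an index $i$ such that $x_i=v$. Its \emph{tip} is $y_i$, and its \emph{pairs} are the sets $\{x_h,y_h\}$ with $h\neq i$.
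\item A \emph{link} consists of two disjoint paths $(x_0,\dots,x_s)$ and $(y_0,\dots,y_{s+1})$ in $H$, where $s\geq0$. Its \emph{anchors} are $x_0$ and $y_0$, its \emph{tip} is $y_{s+1}$, and its \emph{pairs} are the sets $\{x_h,y_h\}$ with $h\in[s]$.
\end{itemize}
A piece with $s$ pairs has $2s+1$ edges. The \emph{support} of a piece $Q$ is the union of its pairs. A partial colouring \emph{matches} $Q$ if it colours the support and makes each pair monochromatic. The \emph{cost} of $Q$ is
$$c(Q):=\prod_{\{x,y\}\text{ a pair of }Q}\frac{a(x)a(y)}{k}\enspace.$$

Consider the paths with $h$ edges that have a given vertex $z$ in a given position. Growing them outwards from $z$ and using \eqref{eq:degree}, we see that
\begin{equation}\label{eq:paths}
\sum_P\;\prod_{x\in V(P)-z}a(x)\leq D^h\enspace.
\end{equation}
Now $1\leq a\leq2$ and $D^{2s+1}k^{-s}\leq\rho^s\sqrt k$. So \eqref{eq:paths} gives the following upper bounds on the total cost of pieces with exactly $s$ pairs:
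\begin{align}
\rho^s\sqrt k&\quad\text{for links with given anchors $x_0$ and $y_0$;}\label{eq:c1}\\
(s+1)\rho^s\sqrt k&\quad\text{for threats at a given vertex;}\label{eq:c2}\\
4s(s+1)\rho^s\sqrt k&\quad\text{for threats whose support contains a given vertex $u$.}\label{eq:c3}
\end{align}
In \eqref{eq:c3} the threat may be at any vertex. There are $s+1$ choices for $i$, there are $2s$ choices for the position of $u$, and $a(u)\leq2$.

An \emph{$m$-witness at $v$} is a tuple $(v;Q_1,\dots,Q_m;\sigma)$, where the $Q_h$ are pieces and $\sigma$ is a partial colouring, with the following properties. Here $T_h$ is the union of the supports of $Q_1,\dots,Q_h$, and $T_0=\varnothing$.
\begin{itemize}
\item[(W1)] $\dom\sigma=T_m$, the colouring $\sigma$ matches each $Q_h$, and no pair of $Q_h$ is contained in $T_{h-1}$.
\item[(W2)] Each $Q_h$ is either a threat at $v$, or a link whose anchors lie in $T_{h-1}$ and have the same colour under $\sigma$.
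\item[(W3)] $|T_m|\leq2r\ell$, and $\sigma$ uses each colour at most $\mu$ times.
\end{itemize}
The weight of the witness is $w_b(\sigma)$.

\begin{claim}\label{cl:witness}
For each vertex $v$, the $m$-witnesses at $v$ have total weight at most $C^m$. For each vertex $u$, the $m$-witnesses (at all vertices) with $u\in\dom\sigma$ have total weight at most $(3C)^m/\eps$.
\end{claim}

\begin{proof}
Both statements hold for $m=0$. Deleting the last piece of an $(m+1)$-witness and restricting its colouring to $T_m$ gives an $m$-witness. Conversely, fix an $m$-witness $W$ with colouring $\sigma$, and a piece $Q$ with no pair inside $\dom\sigma$. Then
\begin{equation}\label{eq:step}
\text{the witnesses that extend $W$ by $Q$ have total weight at most $c(Q)\,w_b(\sigma)$.}
\end{equation}
To see this, treat the disjoint pairs $\{x,y\}$ of $Q$ separately. If neither vertex is in $\dom\sigma$, then there are at most $k$ choices for their common colour, and each contributes a factor $a(x)a(y)/k^2$. If $x$ is in $\dom\sigma$, then there is at most one choice for the colour of $y$, and it contributes $a(y)/k\leq a(x)a(y)/k$.

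By (W2) and (W3), a link that extends $W$ has at most $2r\ell\mu$ possible ordered pairs of anchors. Summing \eqref{eq:c1} and \eqref{eq:c2} over $s$, the pieces that can extend $W$ have total cost at most
\begin{equation}\label{eq:C}
2r\ell\mu\sqrt k/\eps+\sqrt k/\eps^2\leq C\enspace.
\end{equation}
This proves the first statement.

For the second, assume that the bound $B:=(3C)^m/\eps$ holds for $m$-witnesses, for every choice of $u$. Divide the $(m+1)$-witnesses with $u\in\dom\sigma$ into three classes.

Those with $u\in T_m$ have total weight at most $CB$, by \eqref{eq:step} and \eqref{eq:C}.

Next consider those for which $u\notin T_m$ and $Q_{m+1}$ is a threat. Choose the threat first. This determines $v$, and we then choose an $m$-witness at $v$. By \eqref{eq:c3} and \eqref{eq:step}, the total weight is at most
$$\sum_{s\geq0}4s(s+1)\rho^s\sqrt k\cdot C^m\leq8\sqrt k\,\eps^{-3}\,C^m\leq CB\enspace.$$

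Finally consider those for which $u\notin T_m$ and $Q_{m+1}$ is a link, say with $s$ pairs. Choose one of the $2s$ positions for $u$, and then the path of the link that contains $u$. This determines one anchor $z$. Now choose an $m$-witness whose colouring has $z$ in its domain; these have total weight at most $B$. There are then at most $\mu$ choices for the other anchor, from which we grow the other path. By \eqref{eq:paths} and \eqref{eq:step}, the total weight is at most
$$\sum_{s\geq0}2s\,a(u)\,D^{2s+1}k^{-s}\,\mu B\leq4\mu\sqrt k\,\eps^{-2}B\leq CB\enspace.$$
The three bounds add up to $(3C)^{m+1}/\eps$.
\end{proof}

Threats that might cause (W3) to fail are counted separately. An \emph{exception at $v$} is a pair $(Q,\sigma)$, where $Q$ is a threat at $v$ and $\sigma$ is a colouring of exactly the support of $Q$ that matches $Q$, such that either $Q$ has more than $\ell$ pairs, or more than $2q$ pairs of $Q$ have the same colour. Its weight is $w_b(\sigma)$.

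\begin{claim}\label{cl:exception}
The exceptions at a given vertex have total weight at most $64k^{5/4-q}$. The same bound holds for the exceptions (at all vertices) with a given vertex in $\dom\sigma$.
\end{claim}

\begin{proof}
Fix a threat $Q$ with $s$ pairs. At most $k^s$ colourings of its support match $Q$, and each has weight $c(Q)k^{-s}$. If $s\leq\ell$, then the number that give an exception is at most
$$\binom{s}{2q+1}k^{s-2q}\leq k^{(2q+1)/3}\,k^{s-2q}\leq k^{s-q}\enspace.$$
If $s>\ell$, then $\rho^{s/2}\leq e^{-r}\leq k^{-q}$. In both cases, the exceptions with threat $Q$ have total weight at most $k^{-q}\rho^{-s/2}c(Q)$. By \eqref{eq:c2} and \eqref{eq:c3}, each total in the claim is at most
$$4k^{1/2-q}\sum_{s\geq0}(s+1)^2\rho^{s/2}\leq\frac{8k^{1/2-q}}{(1-\sqrt\rho)^3}\leq\frac{64k^{1/2-q}}{\eps^3}\leq64k^{5/4-q}\enspace,$$
since $\sqrt\rho\leq1-\eps/2$.
\end{proof}

Now define
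\begin{align*}
\Psi_v(\phi):={}&\#\{\text{exceptions at $v$ with }\sigma\subseteq\phi\}\\
&+(9C)^{-r}\cdot\#\{\text{$r$-witnesses at $v$ with }\sigma\subseteq\phi\}\enspace.
\end{align*}
By Claims~\ref{cl:witness} and~\ref{cl:exception}, every mass and every load is at most $64k^{5/4-q}+3^{-r}/\eps\leq k^{2-q}$.

It remains to count unavailable colours. Let $\phi$ be a nonrepetitive partial colouring that leaves $v$ uncoloured and passes $\Psi_v$. Let $Y$ be the set of tips of the threats at $v$ that $\phi$ matches. Giving $v$ an unavailable colour creates a repetitive path through $v$. After reversing this path if necessary, $v$ lies in its first half. So the colour appears on a vertex of $Y$, and it suffices to show that $|Y|<9C$.

Since $\Psi_v(\phi)<1$, each threat at $v$ that $\phi$ matches has at most $\ell$ pairs, and at most $2q$ pairs of any one colour. Given $(z_1,\dots,z_r)\in Y^r$, we construct pieces $Q_1,\dots,Q_r$ with tips $z_1,\dots,z_r$. Suppose that $Q_1,\dots,Q_{m-1}$ have been chosen. Take a threat $Q$ at $v$ with tip $z_m$ that $\phi$ matches. Say its path is $(x_1,\dots,x_t,y_1,\dots,y_t)$, with $x_i=v$. If no pair of $Q$ is contained in $T_{m-1}$, then let $Q_m:=Q$. Otherwise, choose a pair $\{x_h,y_h\}\subseteq T_{m-1}$ of $Q$ with $|h-i|$ minimum, and let $Q_m$ be the link with paths
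\begin{align*}
&(x_h,x_{h+1},\dots,x_{i-1})\text{ and }(y_h,y_{h+1},\dots,y_i)&&\text{if }h<i,\\
&(x_h,x_{h-1},\dots,x_{i+1})\text{ and }(y_h,y_{h-1},\dots,y_i)&&\text{if }h>i.
\end{align*}
Let $\sigma$ be the restriction of $\phi$ to $T_r$. Then (W1) and (W2) hold by construction. Each $Q_m$ has at most $\ell$ pairs, and at most $2q$ of any one colour, so (W3) holds as well. Distinct sequences of tips give distinct $r$-witnesses. Hence $(9C)^{-r}|Y|^r\leq\Psi_v(\phi)<1$, and $|Y|<9C$.
\end{proof}

We can now prove Theorem~\ref{thm:upper}, in the following explicit form. (Bounded values of $\Delta$ are covered by \eqref{eq:old}.)

\begin{theorem}\label{thm:precise}
If $\Delta$ is sufficiently large, then every graph $G$ with maximum degree $\Delta$ satisfies
$$\tc(G)\leq\Delta^2+\Delta^{3/2}\log^2\Delta\enspace.$$
\end{theorem}

\begin{proof}
Since $G$ is a subgraph of some $\Delta$-regular graph, we may assume that $G$ is $\Delta$-regular. Let
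$$\eta:=\tfrac13\Delta^{-1/2}\log^2\Delta,\qquad k:=\lceil(1+2\eta)\Delta^2\rceil,\qquad J:=\lceil\log_2\log\Delta\rceil,\qquad q:=3J+3\enspace.$$
It is enough to colour $G$ from arbitrary lists of size $k$. For $0\leq j\leq J$, let $\eta_j:=\eta^{1-2^{-j}}$. Then $1=\eta_0>\eta_1>\dots>\eta_J>\eta$ and $\eta_j^2=\eta\,\eta_{j-1}$. Also $\eta_J\leq\eta\,\Delta^{1/(2\log\Delta)}<2\eta$.

\begin{claim}\label{cl:chain}
There are sets $V(G)=W_0\supseteq W_1\supseteq\dots\supseteq W_{J-1}$ such that for every vertex $x$ and every $j<J$,
$$\tfrac12\eta_j\Delta\leq|N_G(x)\cap W_j|\leq2\eta_j\Delta\enspace.$$
\end{claim}

\begin{proof}
Give the vertices independent uniform labels from $[0,1]$, and let $W_j$ consist of those with label at most $\eta_j$. By the Chernoff bounds, the condition at $x$ fails for some $j$ with probability at most $p:=2Je^{-\eta\Delta/8}$. This event is mutually independent of the corresponding events at all but at most $\Delta^2$ other vertices. Since $ep(\Delta^2+1)\leq1$, the Lov\'asz Local Lemma (see \cite{AS}) shows that all these events can be avoided.
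\end{proof}

Let $W_J:=\varnothing$. For $j\in[J]$, let $V_j:=W_{j-1}\setminus W_j$ and $H_j:=G[V_1\cup\dots\cup V_j]$, and let
$$\eps_j:=\frac{\eta_j}4\qquad\text{and}\qquad\gamma_j:=\frac{\eta}{8J\eta_{j-1}}=\frac{\eta^2}{8J\eta_j^2}\leq1\enspace.$$
For $x\in V_j$, let $a(x):=1+\gamma_j$ and $b(x):=k/a(x)$. By Claim~\ref{cl:chain}, every vertex $x$ satisfies
$$\sum_{y\in N_G(x)}(a(y)-1)\leq\sum_{j=1}^J2\eta_{j-1}\Delta\,\gamma_j=\frac{\eta\Delta}4\enspace.$$
Hence, for $j<J$ and $x\in V(H_j)$,
$$\sum_{y\in N_{H_j}(x)}a(y)\leq\Delta-\frac{\eta_j\Delta}2+\frac{\eta\Delta}4\leq(1-\eps_j)\Delta\leq\sqrt{(1-\eps_j)k}\enspace.$$
For $j=J$ the sum is at most $(1+\eta/4)\Delta$. This is again at most $\sqrt{(1-\eps_J)k}$, because $\eps_J\leq\eta/2$ and $(1+\eta/4)^2\leq(1-\eta/2)(1+2\eta)$. Since $k^{-1/4}\leq\eps_j\leq\frac14$ and $q\leq\log k$, Lemma~\ref{lem:tests} applies to each $H_j$ with $\eps=\eps_j$.

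Regard the resulting tests as tests on $V(G)$, and take the union of the $J$ families. This union is $(b,(2k^2)^{-J})$-light, since $Jk^{2-q}\leq k^{-3J}\leq(2k^2)^{-J}$.

Let $u\in V_j$, and let $\phi$ be a nonrepetitive partial colouring that passes all the tests and has $\dom\phi\subseteq V(H_j)-u$. By Lemma~\ref{lem:tests}, the number of colours unavailable at $u$ is at most
$$F_j:=300\,q^4(\log k)^3\sqrt k/\eps_j^2=\Oh(J^4\log^3\Delta)\cdot\frac{\Delta}{\eta_j^2}\enspace,$$
where the implied constant is absolute. On the other hand,
$$k-b(u)=\frac{k\gamma_j}{1+\gamma_j}\geq\frac{\Delta^2\gamma_j}2=\frac{\log^4\Delta}{144J}\cdot\frac{\Delta}{\eta_j^2}\enspace.$$
Since $J^5=o(\log\Delta)$, we have $b(u)+J\leq k-F_j$ for large $\Delta$. Thus all the hypotheses of Lemma~\ref{lem:rounds} hold, and $G$ has a nonrepetitive colouring from its lists.
\end{proof}

\section{Lower Bound Proof}

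Let $G(n,p)$ be the random graph on $[n]$ in which each pair is an edge independently with probability $p\in(0,1)$. A set $\A$ of graphs on $[n]$ is \emph{decreasing} if it is closed under deleting edges. For $G\in\A$, a pair $uv$ of distinct vertices is \emph{blocked} if $G+uv\notin\A$. Let $\beta(G)$ be the number of unordered blocked pairs. We need two standard facts about a nonempty decreasing set $\A$ and the graph $G=G(n,p)$.
\begin{itemize}
\item \emph{Harris's inequality} \cite{Harris}. If $f$ is \emph{increasing}, meaning that adding edges never reduces it, then $\E[f(G)\mid\A]\leq\E f(G)$. In particular, decreasing events are positively correlated.
\item The \emph{Margulis--Russo formula} (see \cite{Russo}), in the form
\begin{equation}\label{eq:russo}
\frac{\mathrm d}{\mathrm dp}\log\PP(\A)=-\frac{\E[\beta(G)\mid\A]}{1-p}\enspace.
\end{equation}
The usual form says that $-\frac{\mathrm d}{\mathrm dp}\PP(\A)$ is the sum, over all pairs $e$, of the probability that $G-e\in\A$ and $G+e\notin\A$. Multiplying this probability by $1-p$ gives the probability that $G\in\A$ and $e$ is blocked, and \eqref{eq:russo} follows.
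\end{itemize}

The heart of the proof is the next lemma. We build a repetitive path one edge at a time. If few pairs were blocked, then each step would nearly preserve a normalised count of partial paths. This is impossible, because the count starts at $1$ and ends at $0$.

\begin{lemma}\label{lem:blocked}
For all integers $k,t\geq2$ there exists $n_0$ such that the following holds for $n\geq n_0$. Let $\phi:[n]\to[k]$, and let $\A$ be the set of graphs on $[n]$ in which no path on $2t$ vertices is repetitive under $\phi$. Let $d$ be a real number such that
\begin{equation}\label{eq:d}
4t\leq d\leq k/2\qquad\text{and}\qquad k^t\leq d^{2t-3}\enspace.
\end{equation}
Then $G=G(n,d/n)$ satisfies $\E[\beta(G)\mid\A]\geq n^2/(16t)$.
\end{lemma}

\begin{proof}
In this proof, $o(1)$ denotes a quantity that tends to $0$ as $n\to\infty$ with $k$ and $t$ fixed, uniformly in $\phi$ and $d$. For $u,v\in[n]$, let
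$$K(u,v):=\begin{cases}n/|\phi^{-1}(\phi(u))|&\text{if }\phi(u)=\phi(v),\\0&\text{otherwise.}\end{cases}$$
This function is symmetric. Whatever the sizes of the colour classes,
\begin{equation}\label{eq:K}
\frac1n\sum_vK(u,v)=1\quad\text{for each }u,\qquad\text{and}\qquad\frac1{n^2}\sum_{u,v}K(u,v)^2\leq k\enspace,
\end{equation}
since each nonempty class contributes exactly $1$ to the second expression. For $j\in[2t]$ and $\bv=(v_1,\dots,v_j)\in[n]^j$, let
$$\omega(\bv):=\prod_{i=1}^{j-t}K(v_i,v_{i+t})\enspace,$$
which is $1$ when $j\leq t$. Distinct factors involve disjoint pairs of coordinates. So, for a uniformly random $\bv\in[n]^j$, the mean of $\omega(\bv)$ is $1$ and the mean of $\omega(\bv)^2$ is at most $k^t$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:collision}
n^{-j}\sum_{\substack{\bv\in[n]^j\text{ with}\\\text{a repeated entry}}}\omega(\bv)\leq\sqrt{k^tj^2/n}=o(1)\enspace.
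\end{equation}

For $j\in[2t]$, define
$$X_j:=\frac1{nd^{j-1}}\sum\omega(v_1,\dots,v_j)\enspace,$$
where the sum is over all paths $(v_1,\dots,v_j)$ in $G$. Then $X_1=1$, and $X_{2t}=0$ whenever $G\in\A$. For $j\in[2t-1]$ and $(u,v)\in[n]^2$, define
$$Y_j(u,v):=\frac1{d^{j-1}}\sum\omega(v_1,\dots,v_j,v)\enspace,$$
where the sum is over all paths $(v_1,\dots,v_j)$ in $G-v$ with $v_j=u$. In particular, $Y_j(u,u)=0$. Each $Y_j(u,v)$ is an increasing function of $G$ that does not depend on whether $uv$ is an edge. Write $y_+:=\max\{y,0\}$.

\begin{claim}\label{cl:moment}
For each $j\in[2t-1]$,
$$\frac1{n^2}\sum_{u,v}\E\big(Y_j(u,v)-2\big)_+\leq\frac1d+o(1)\enspace.$$
\end{claim}

\begin{proof}
The average of $\E Y_j(u,v)$ over $(u,v)\in[n]^2$ is $n^{-(j+1)}\sum\omega(\bv)$, where $\bv$ ranges over the sequences of $j+1$ distinct vertices. By \eqref{eq:collision}, this average is $1-o(1)$.

Now expand $n^{-2}\sum_{u,v}\E[Y_j(u,v)^2]$ as a sum over pairs $(\bv,\bv')$ of such sequences with $v_j=v'_j$ and $v_{j+1}=v'_{j+1}$. Group these pairs by their \emph{pattern}, which records the equalities between entries of $\bv$ and entries of $\bv'$. The number of patterns is bounded in terms of $t$.

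Fix a pattern. Let $U$ be the union of the paths $(v_1,\dots,v_j)$ and $(v_1',\dots,v_j')$. Say that $U$ has $f$ vertices and $m$ edges. Note that $U$ is connected, $m\leq2(j-1)$, and $v_{j+1}\notin V(U)$. Let $\theta$ be the mean of $\omega(\bv)\omega(\bv')$ when the $f+1$ vertices of the pattern are chosen independently and uniformly from $[n]$. The pattern contributes at most
$$n^{-2}\,d^{-2(j-1)}\,(d/n)^m\,n^{f+1}\,\theta=n^{f-1-m}\,d^{\,m-2(j-1)}\,\theta\enspace.$$
By the Cauchy--Schwarz inequality, $\theta\leq k^t$. If $U$ has a cycle, then $m\geq f$ and the contribution is $o(1)$.

Suppose that $U$ is a tree. Then, for some $s$ with $0\leq s\leq j-1$, the sequences $\bv$ and $\bv'$ agree in their last $s+2$ entries and have no other entry in common. There is one pattern for each $s$. It has $m=f-1=2(j-1)-s$, so it contributes at most $d^{-s}\theta$. If $K(v_i,v_{i+t})$ is a factor of $\omega(\bv)$ and $v_i$ is not a common entry, then $v_i$ occurs in no other factor of $\omega(\bv)\omega(\bv')$. By \eqref{eq:K}, averaging over $v_i$ replaces this factor by $1$. The same applies to $\bv'$. What remains is a product of $(s+2-t)_+$ terms $K(v_i,v_{i+t})^2$ in disjoint pairs of variables. Thus $\theta\leq k^{(s+2-t)_+}$.

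Summing over the patterns, and using $s\leq2t-2$ and \eqref{eq:d}, we obtain
\begin{align*}
\frac1{n^2}\sum_{u,v}\E[Y_j(u,v)^2]&\leq\sum_{s=0}^{t-2}d^{-s}+\sum_{s=t-1}^{2t-2}d^{-s}k^{s+2-t}+o(1)\\
&\leq1+\frac2d+\frac{2k^t}{d^{2t-2}}+o(1)\;\leq\;1+\frac4d+o(1)\enspace.
\end{align*}
Hence the average of $\E[(Y_j(u,v)-1)^2]$ is at most $4/d+o(1)$. The claim follows, since $(y-2)_+\leq(y-1)^2/4$ for all real $y$.
\end{proof}

Write $\E_\A$ for expectation conditional on $\A$, and let $\gamma:=2\,\E_\A\beta(G)/n^2$.

\begin{claim}\label{cl:step}
For each $j\in[2t-1]$,
$$\E_\A X_{j+1}\geq\E_\A X_j-2\gamma-\frac1d-o(1)\enspace.$$
\end{claim}

\begin{proof}
Splitting off the last edge of each path gives
$$X_{j+1}=\frac1{nd}\sum_{u\neq v}Y_j(u,v)\,\one[uv\in E(G)]\enspace.$$
When $uv$ is an edge, $G\in\A$ is equivalent to $G+uv\in\A$. Neither the latter event nor $Y_j(u,v)$ depends on whether $uv$ is an edge. Hence
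$$\E\big[X_{j+1}\,\one[G\in\A]\big]=\frac1{n^2}\sum_{u\neq v}\E\big[Y_j(u,v)\,\one[G+uv\in\A]\big]\enspace.$$
Now $G+uv\in\A$ if and only if $G\in\A$ and $uv$ is not blocked. Dividing by $\PP(\A)$,
\begin{equation}\label{eq:split}
\E_\A X_{j+1}=\frac1{n^2}\sum_{u\neq v}\E_\A Y_j(u,v)-\frac1{n^2}\sum_{u\neq v}\E_\A\big[Y_j(u,v)\,\one[uv\text{ is blocked}]\big]\enspace.
\end{equation}

Consider the first term on the right. By \eqref{eq:K}, the average of $\omega(v_1,\dots,v_j,v)$ over $v\in[n]$ is $\omega(v_1,\dots,v_j)$. Thus $n^{-2}\sum_{u\neq v}Y_j(u,v)=X_j-R_j$, where
$$R_j:=\frac1{n^2d^{j-1}}\sum_{\substack{\text{paths }(v_1,\dots,v_j)\\\text{in }G}}\;\sum_{i=1}^j\omega(v_1,\dots,v_j,v_i)\enspace.$$
The function $R_j$ is increasing, and $\E R_j=o(1)$ by \eqref{eq:collision}. By Harris's inequality, the first term is at least $\E_\A X_j-o(1)$.

For the second term, use the inequality
$$Y_j(u,v)\,\one[uv\text{ is blocked}]\leq2\cdot\one[uv\text{ is blocked}]+\big(Y_j(u,v)-2\big)_+\enspace.$$
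The last summand is increasing, so by Harris's inequality, conditioning on $\A$ does not increase its expectation. By Claim~\ref{cl:moment}, the quantity subtracted in \eqref{eq:split} is at most $2\gamma+1/d+o(1)$.
\end{proof}

Sum Claim~\ref{cl:step} over $j\in[2t-1]$. Since $\E_\A X_1=1$ and $\E_\A X_{2t}=0$ and $d\geq4t$,
$$1\leq4t\gamma+\frac{2t-1}{4t}+o(1)\leq4t\gamma+\frac12$$
for large $n$. Therefore $\gamma\geq1/(8t)$, which is the assertion of the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let
$$t:=\lceil\sqrt\Delta/6\rceil,\qquad d_0:=\Delta-64\,t\log\Delta,\qquad k:=\lfloor d_0^2\,\Delta^{-3/t}\rfloor\enspace.$$
Since $\Delta^{-3/t}\geq1-3(\log\Delta)/t$ and $\Delta$ is large,
\begin{equation}\label{eq:k}
k+1\geq\Delta^2-128\,t\Delta\log\Delta-\frac{3\Delta^2\log\Delta}t\geq\Delta^2-40\,\Delta^{3/2}\log\Delta\enspace.
\end{equation}
Every $d\in[d_0,\Delta]$ satisfies $4t\leq d\leq k/2$ and $k^t\leq d^{2t}\Delta^{-3}\leq d^{2t-3}$, so \eqref{eq:d} holds throughout this interval. Let $n$ be sufficiently large in terms of $\Delta$ and $g$.

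Fix $\phi:[n]\to[k]$, and let $\A$ be as in Lemma~\ref{lem:blocked}. By that lemma and \eqref{eq:russo}, the derivative of $\log\PP(G(n,p)\in\A)$ is at most $-n^2/(16t)$ for $d_0/n\leq p\leq\Delta/n$. Hence $G:=G(n,\Delta/n)$ satisfies
$$\PP(G\in\A)\leq\exp\Big(-\frac{\Delta-d_0}{n}\cdot\frac{n^2}{16t}\Big)=\Delta^{-4n}\enspace.$$
There are $k^n\leq\Delta^{2n}$ choices for $\phi$, and so
\begin{equation}\label{eq:union}
\PP\big(\pi(G)\leq k\big)\leq\Delta^{-2n}\enspace.
\end{equation}

By Markov's inequality, each vertex has degree at most $\Delta$ with probability at least $1/(\Delta+1)$. There are at most $n^i$ possible cycles of length $i$, and each is absent with probability $1-(\Delta/n)^i\geq\exp(-2(\Delta/n)^i)$. All these events are decreasing. By Harris's inequality, $G$ has maximum degree at most $\Delta$ and girth at least $g$ with probability at least
$$(\Delta+1)^{-n}\exp\Big(-2\sum_{i=3}^{g-1}\Delta^i\Big)\enspace.$$
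For large $n$ this exceeds the bound in \eqref{eq:union}. So some graph with maximum degree at most $\Delta$ and girth at least $g$ has nonrepetitive chromatic number at least $k+1$. Adding a disjoint copy of $K_{1,\Delta}$ makes the maximum degree exactly $\Delta$. The theorem now follows from \eqref{eq:k}.
\end{proof}

\section{Open problems}

Our results leave the following questions.

\begin{itemize}
\item What is the second-order term in Corollary~\ref{cor:main}? We do not even know its sign. In particular, is $\tc(G)\leq\Delta^2+\Oh(\Delta)$ for every graph $G$ with maximum degree $\Delta$?

\item Is there an explicit construction of graphs with maximum degree $\Delta$ and $\pi(G)=\Omega(\Delta^2)$?

\item Can a colouring as in Theorem~\ref{thm:precise} be found in randomised polynomial time? The proof of Lemma~\ref{lem:one} does not provide an algorithm.

\item Alon et al.\ \cite{AGHR} also showed that $\Oh(\Delta^2)$ colours suffice for nonrepetitive \emph{edge} colourings. What is the correct order in that setting? Our proof of Theorem~\ref{thm:lower} does not carry over, because there are too many edge colourings for the union bound.
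\end{itemize}

\begin{thebibliography}{99}

\bibitem{AN}
\textsc{Michael Aizenman and Charles M. Newman}.
Tree graph inequalities and critical behavior in percolation models.
\emph{J. Statist. Phys.}, 36:107--143, 1984.

\bibitem{AGHR}
\textsc{Noga Alon, Jaros{\l}aw Grytczuk, Mariusz Ha{\l}uszczak, and Oliver Riordan}.
Nonrepetitive colorings of graphs.
\emph{Random Structures Algorithms}, 21(3-4):336--346, 2002.

\bibitem{AS}
\textsc{Noga Alon and Joel H. Spencer}.
\emph{The Probabilistic Method}. Wiley, 4th edition, 2016.

\bibitem{DJKW}
\textsc{Vida Dujmovi\'c, Gwena\"el Joret, Jakub Kozik, and David R. Wood}.
Nonrepetitive colouring via entropy compression.
\emph{Combinatorica}, 36(6):661--686, 2016. arXiv:1112.5524.

\bibitem{ES}
\textsc{Paul Erd\H{o}s and John L. Selfridge}.
On a combinatorial game.
\emph{J. Combin. Theory Ser. A}, 14:298--301, 1973.

\bibitem{GMP}
\textsc{Daniel Gon\c{c}alves, Micka\"el Montassier, and Alexandre Pinlou}.
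Entropy compression method applied to graph colorings. 2014. arXiv:1406.4380.

\bibitem{Gry}
\textsc{Jaros{\l}aw Grytczuk}.
Nonrepetitive colorings of graphs---a survey.
\emph{Int. J. Math. Math. Sci.}, 74639, 2007.

\bibitem{HJ}
\textsc{Jochen Harant and Stanislav Jendrol'}.
Nonrepetitive vertex colorings of graphs.
\emph{Discrete Math.}, 312(2):374--380, 2012.

\bibitem{HS17}
\textsc{David G. Harris and Aravind Srinivasan}.
Algorithmic and enumerative aspects of the Moser--Tardos distribution.
\emph{ACM Trans. Algorithms}, 13(3), 2017. arXiv:1507.02674.

\bibitem{HS19}
\textsc{David G. Harris and Aravind Srinivasan}.
The Moser--Tardos framework with partial resampling.
\emph{J. ACM}, 66(5), 2019. arXiv:1406.5943.

\bibitem{Harris}
\textsc{Theodore E. Harris}.
A lower bound for the critical probability in a certain percolation process.
\emph{Proc. Cambridge Philos. Soc.}, 56:13--20, 1960.

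\bibitem{Ros20}
\textsc{Matthieu Rosenfeld}.
Another approach to non-repetitive colorings of graphs of bounded degree.
\emph{Electron. J. Combin.}, 27(3):P3.43, 2020. arXiv:2006.09094.

\bibitem{Ros26}
\textsc{Matthieu Rosenfeld}.
Avoiding squares over words with lists of size three. 2026. arXiv:2611.26768.

\bibitem{Russo}
\textsc{Lucio Russo}.
On the critical percolation probabilities.
\emph{Z. Wahrsch. Verw. Gebiete}, 56:229--237, 1981.

\bibitem{Thue}
\textsc{Axel Thue}.
\"Uber unendliche Zeichenreihen.
\emph{Norske Vid. Selsk. Skr. I. Mat. Nat. Kl. Christiania}, 7:1--22, 1906.

\bibitem{WW}
\textsc{Ian M. Wanless and David R. Wood}.
A general framework for hypergraph coloring.
\emph{SIAM J. Discrete Math.}, 36(3), 2022. arXiv:2008.00775.

\bibitem{Wood}
\textsc{David R. Wood}.
Nonrepetitive graph colouring.
\emph{Electron. J. Combin.}, DS24, 2021. arXiv:2009.02001.

\end{thebibliography}

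\end{document}
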